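\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\allowdisplaybreaks

\title[The integrability threshold for partial regularity]{The sharp integrability threshold for partial regularity in the stationary nonlinear Schr\"odinger equation}
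\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35J61, 35B65; Secondary: 35Q55, 35J92}
\keywords{nonlinear Schr\"odinger equation, distributional solutions, partial regularity, supercritical exponent}

\begin{abstract}
We study real-valued distributional solutions of $-\Delta u+V(x)u=\Gamma(x)|u|^{p-1}u$ in $\R^n$ for $n\geq3$ and $p>\frac{n}{n-2}$. It is classical that solutions in $L^{n(p-1)/2}_{loc}$ are locally bounded. We prove that no regularity at all survives below this exponent if $n=3$, or if $n\geq4$ and $p<\frac{n+1}{n-3}$: for $p\leq q<\frac{n(p-1)}{2}$, bounded $V$ and continuous $\Gamma>0$, the generic solution in $L^q$ is unbounded on every open set. The bound $\frac{n+1}{n-3}$ cannot be raised, because solutions of the Lane--Emden equation in $L^{(3p+1)/2}_{loc}$ are partially regular. The construction uses rapidly oscillating approximate solutions whose phase is the $\frac{2(p+1)}{p-1}$-capacitary potential of a segment.
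\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this paper is the regularity of real-valued distributional solutions of the stationary nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
-\Delta u+V(x)u=\Gamma(x)|u|^{p-1}u\quad\text{in }\R^n,\qquad n\geq3.
\end{equation}
Mandel and Reichel \cite{MR} showed that such solutions are regular if $1<p<\frac{n}{n-2}$. For $p$ slightly larger than $\frac{n}{n-2}$ they constructed solutions with one singular point which lie in $L^q$ for all $q<\frac{n(p-1)}{2}$. This exponent is the one dictated by scaling, and for $p>\frac n{n-2}$ every solution in $L^{n(p-1)/2}_{loc}$ is locally bounded. A point singularity shows that no smaller exponent gives regularity \emph{everywhere}. It leaves open a more basic question: how much integrability forces a solution to be regular \emph{somewhere}?

\smallskip

Two lines of work bear on this question, both mainly for the Lane--Emden equation $-\Delta u=|u|^{p-1}u$. First, large singular sets have been produced by gluing. Pacard \cite{Pac1} prescribed arbitrary closed singular sets for $p=\frac{n}{n-2}$, Chen and Lin \cite{CL} did so for $\frac n{n-2}<p<\frac{n+2\sqrt{n-1}}{n-4+2\sqrt{n-1}}$, and Mazzeo and Pacard \cite{MP} prescribed submanifolds. For recent work on boundary singularities see \cite{AKW,SZ}. The interior constructions start from rapidly decaying radial singular solutions, and these exist only when $p$ is subcritical in the variables on which they depend. Second, for $p>\frac{n+2}{n-2}$ Pacard \cite{Pac2} proved partial regularity of solutions in $H^1\cap L^{p+1}$ which are \emph{stationary}, that is, critical under variations of the domain. This theory was developed further by Wang and Wei \cite{WW} and by Fu, Wang and Zhang \cite{FWZ}. For harmonic maps Rivi\`ere \cite{Riv} showed that stationarity cannot be dropped. We know of no published result which answers the question above for any $p>\frac{n+2}{n-2}$.

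\smallskip

Here we answer it for all $p>3$ in dimension three, and for $\frac n{n-2}<p<\frac{n+1}{n-3}$ in higher dimensions. In this range there is no intermediate regime. At $q=\frac{n(p-1)}2$ all $L^q$-solutions are regular, and for any smaller $q\geq p$ the generic $L^q$-solution is singular at every point.

\smallskip

The main difficulty comes from the Pohozaev identity, which rules out localized smooth solutions that could serve as building blocks. A typical radial solution of the supercritical equation, followed towards the origin, oscillates faster and faster and has infinite energy. To leading order its phase is a radial $m$-harmonic function, where $m=\frac{2(p+1)}{p-1}$. We replace this phase by the $m$-capacitary potential of a short segment. Along the segment the oscillations close up smoothly, because $p$ is subcritical in the $n-1$ transversal variables. A substantial error remains only at the two end points. We remove it by inserting smaller copies of the same structure, and so on.

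\smallskip

Several ingredients are borrowed. The oscillatory expansion is the nonlinear WKB method of Whitham and Luke \cite{Whi,Luk}. A segment with two singular ends resembles the dipoles in \cite{Riv}. Moving an error to smaller scales, and the use of Baire's theorem, come from convex integration \cite{DLS}; see \cite{GGN,QZ} for recent applications to other scalar equations.

\medskip

Let $\Omega\subset\R^n$ be open and nonempty. Our assumptions on the coefficients are:
\begin{enumerate}
\item[(H1)] $V,\Gamma\in L^\infty_{loc}(\R^n)$.
\item[(H2)] $\Gamma$ is continuous and positive on $\Omega$.
\end{enumerate}

\begin{definition}
A function $u\in L^p_{loc}(\R^n)$ is a distributional solution of \eqref{NLS} if
$$\int_{\R^n}u(-\Delta\varphi+V\varphi)\,dx=\int_{\R^n}\Gamma|u|^{p-1}u\varphi\,dx\quad\text{for all }\varphi\in C_c^\infty(\R^n).$$
Its singular set $\Sing(u)$ consists of the points which have no neighbourhood on which $u$ is essentially bounded.
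\end{definition}

Outside the closed set $\Sing(u)$ a solution lies in $W^{2,s}_{loc}$ for all $s<\infty$. We read $\frac{n+1}{n-3}$ as $\infty$ when $n=3$.

\begin{theorem}[Below the threshold]\label{Thm flex}
Assume (H1), (H2) and
$$\frac n{n-2}<p<\frac{n+1}{n-3},\qquad p\leq q<\frac{n(p-1)}2 .$$
Let $u_0$ be a distributional solution of \eqref{NLS}. Let $\mathcal S$ be the set of all distributional solutions $u$ with $u-u_0\in L^q(\R^n)$ and $u=u_0$ outside $\Omega$, equipped with the $L^q$-distance. Then $\mathcal S$ is complete, and
$$\{u\in\mathcal S:\ \Sing(u)\supset\overline\Omega\}\quad\text{is a dense $G_\delta$-subset of }\mathcal S.$$
In particular, \eqref{NLS} has solutions of arbitrarily small $L^q(\R^n)$-norm which vanish outside $\Omega$ and satisfy $\Sing(u)=\overline\Omega$.
\end{theorem}

The first part of the next theorem is classical, and the second is a short deduction from the partial regularity theory. Together they show that Theorem~\ref{Thm flex} is sharp.

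\begin{theorem}[Above the threshold]\label{Thm rigid}
Assume (H1), let $p>\frac n{n-2}$ and let $u$ be a distributional solution of \eqref{NLS}.
\begin{enumerate}
\item If $u\in L^{n(p-1)/2}_{loc}(\R^n)$ then $\Sing(u)=\emptyset$.
\item If $V=0$, $\Gamma=1$, $p>\frac{n+2}{n-2}$ and $u\in L^{(3p+1)/2}_{loc}(\R^n)$, then $u$ is stationary and $\Sing(u)$ has Hausdorff dimension at most $n-\frac{2(p+1)}{p-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{enumerate}
\item We have $\frac{3p+1}2<\frac{n(p-1)}2$ exactly when $p>\frac{n+1}{n-3}$. Hence Theorem~\ref{Thm flex} is false for every such $p$.
\item For $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$, stationary solutions of the Lane--Emden equation lie locally in weak $L^{n(p-1)/2}$, see \cite{FWZ}. Theorem~\ref{Thm flex} shows that no smaller Lebesgue exponent can replace stationarity. For $u_0=0$ and $q\geq p+1$ our solutions lie in $H^1_{loc}\cap L^{p+1}$, by the interpolation in Section~\ref{sec rigid}.
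\item For $p\geq\frac{n+1}{n-3}$ we do not determine the threshold. Let $V=0$, $\Gamma=1$ and $m=\frac{2(p+1)}{p-1}$. Applying Theorem~\ref{Thm flex} in $\R^{\lceil m\rceil}$ and adding dummy variables gives nowhere bounded solutions in $L^q_{loc}(\R^n)$ for $q<\lceil m\rceil\frac{p-1}2$. So the threshold lies between $\lceil m\rceil\frac{p-1}2$ and $(m+1)\frac{p-1}2=\frac{3p+1}2$. The gap tends to zero as $m$ decreases to an integer $\geq3$.
\item The construction relies on changes of sign. We make no claim about positive solutions.
\end{enumerate}
\end{remark}

We write $f(s)=|s|^{p-1}s$ and
$$a=\frac2{p-1},\qquad b=n-2-a,\qquad m=2a+2 .$$
Then $p>\frac n{n-2}$ means $b>0$, and $p>\frac{n+2}{n-2}$ means $m<n$. The condition $p<\frac{n+1}{n-3}$ means $m>n-1$, or equivalently $a+1>b$. Balls are denoted by $B_r(x)$, with $B_r=B_r(0)$. The positive constants $c,C$ may vary from one occurrence to the next, and $A\approx B$ stands for $cB\leq A\leq CB$.

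\section{Proof of Theorem \ref{Thm flex}}

Let $p$ be as in Theorem~\ref{Thm flex}. Until the end of the proof of Proposition~\ref{Prop local} we assume $p<q<\frac{n(p-1)}2$, and we put
$$d=n-aq\in(0,b),\qquad \kappa=d/b\in(0,1).$$
If $\tilde u=r^au(x_0+r\,\cdot)$ with $r\leq1$, then $\int|u|^q=r^d\int|\tilde u|^q$ and $\int|\Delta u|=r^b\int|\Delta\tilde u|\leq r^d\int|\Delta\tilde u|$.

\subsection{Approximate solutions}

A \emph{gauge} is a function $\rho:B_3\to(0,\infty)$ with Lipschitz constant at most $\frac1{10}$ and $\rho(x)\leq\frac1{10}(3-|x|)$. It plays the role of a local length scale. For $g\in L^\infty_{loc}(B_3)$ we define the \emph{size} and the \emph{cost} of $g$ by
$$\cE_\rho[g](x)=\rho(x)^{a+2}\|g\|_{L^\infty(B_{\rho(x)}(x))},\qquad \cC_\rho[g]=\int_{B_3}\cE_\rho[g]^\kappa\rho^{d-n}\,dx .$$
Both are subadditive in $g$. If $\cE_\rho[g]\leq1$, then $|g|\leq\cE_\rho[g]\rho^{b-n}\leq\cE_\rho[g]^\kappa\rho^{d-n}$, so that
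\begin{equation}\label{L1cost}
\|g\|_{L^1(B_3)}\leq\cC_\rho[g].
\end{equation}

Let $\mathcal U$ be the set of radial solutions $U\in C^2(\R^n\setminus\{0\})$ of $-\Delta U=f(U)$ with $|U(1)|+|U'(1)|\leq1$. The next proposition is the core of the paper. It says that the singularity of any such solution can be filled in at arbitrarily small cost.

\begin{proposition}[Existence of approximate solutions]\label{Prop fill}
There is $c_0>0$ such that for all $U\in\mathcal U$ and $\eta>0$ there are $W\in W^{2,\infty}(B_3)$ and a gauge $\rho$ with the following properties:
\begin{enumerate}
\item[(i)] $W=U$ for $|x|\geq\frac14$.
\item[(ii)] $|W|\leq\rho^{-a}$ in $B_3$, and $\rho\geq c_0$ for $\frac12\leq|x|\leq\frac52$.
\item[(iii)] $G:=-\Delta W-f(W)$ satisfies $\cE_\rho[G]\leq\eta$ and $\cC_\rho[G]\leq\eta$.
\end{enumerate}
\end{proposition}

The proof is prepared in Appendix A and carried out in Appendix B.

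\subsection{Reduction of the defect}

In this subsection we assume
\begin{equation}\label{tau}
|V|\leq\tau,\qquad|\Gamma-1|\leq\tau\qquad\text{in }B_3 .
\end{equation}
This is preserved by rescaling from a smaller ball to $B_3$. The \emph{defect} of $u$ is $g[u]=-\Delta u+Vu-\Gamma f(u)$. Given $e_0\in(0,1)$, we call a pair $(u,\rho)$ \emph{admissible} if $u\in L^\infty(B_3)$, $\Delta u\in L^\infty_{loc}(B_3)$, $\rho$ is a gauge, and
$$|u|\leq\rho^{-a},\qquad\cE_\rho[g[u]]\leq e_0,\qquad\cC:=\cC_\rho[g[u]]<\infty .$$
We call $\cC$ the cost of the pair.

\begin{proposition}\label{Prop step}
For every $\eps_*>0$ there are $e_0,\tau\in(0,1)$ and $A>0$ such that the following holds under \eqref{tau}. For every admissible pair $(u,\rho)$ there are a function $u'$ on $B_3$ and at most countably many disjoint balls $B_{3r_i}(x_i)\subset B_3$ such that:
\begin{enumerate}
\item[(i)] $g[u']=0$ almost everywhere outside these balls. Each function $r_i^au'(x_i+r_i\,\cdot)$ forms, with a suitable gauge, an admissible pair for the rescaled equation. The costs $\cC_i$ of these pairs satisfy $\sum_ir_i^d\cC_i\leq\frac12\cC$.
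\item[(ii)] If $u'-u$ is extended by zero, its Laplacian is an integrable function vanishing outside $B_3$, and $\|u'-u\|_{L^q}^q+\|\Delta(u'-u)\|_{L^1}\leq A\,\cC$.
\item[(iii)] $|u'-u|\leq\eps_*\rho^{-a}\sup\cE_\rho[g[u]]$ on a subset of $B_1\setminus\bigcup_iB_{3r_i}(x_i)$ of positive measure.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g=g[u]$. If $g=0$ we take $u'=u$, so assume $g\neq0$. We shall choose, in this order, $h$ small, $R$ large, $e_0$ small and $\tau$ small. The constants $C$ do not depend on these parameters.

\smallskip\noindent
{\em Step 1: A majorant and a net.} Put
\begin{gather*}
k(x,y)=\Big(\frac{\rho(x)\rho(y)}{(\rho(x)+\rho(y)+|x-y|)^2}\Big)^{n/\kappa},\\
e(x)=\esssup_{y\in B_3}\,\rho(y)^{a+2}|g(y)|\,k(x,y).
\end{gather*}
Then $0<e\leq\sup\cE_\rho[g]\leq e_0$ and $|g|\leq Ce\rho^{-a-2}$. Moreover $e(x)\approx e(x')$ if $|x-x'|\leq2\rho(x)$. For almost every $y$ we have $\rho(y)^{a+2}|g(y)|\leq C\cE_\rho[g](y')$ whenever $|y'-y|<\rho(y)/2$. Therefore
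$$e(x)^\kappa\leq C\int_{B_3}\cE_\rho[g](y)^\kappa\, k(x,y)^\kappa\rho(y)^{-n}\,dy.$$
Since $\int k(x,y)^\kappa\rho(x)^{d-n}dx\leq\rho(y)^n\int(\rho(y)+|x-y|)^{d-2n}dx\leq C\rho(y)^d$, we obtain $\int e^\kappa\rho^{d-n}dx\leq C\cC$.

Choose a maximal family of disjoint balls $B_{h\rho_i}(x_i)$, where $\rho_i=\rho(x_i)$. Partition $B_3$ into measurable sets $Q_i$ with $B_{h\rho_i}(x_i)\subset Q_i\subset B_{3h\rho_i}(x_i)$. Set
$$\mu_i=e(x_i)\rho_i^b,\qquad r_i=R\mu_i^{1/b},\qquad t_i(x)=|x-x_i|+r_i .$$
Then $r_i\leq Re_0^{1/b}\rho_i\leq h\rho_i/100$ for small $e_0$, and
\begin{equation}\label{sumr}
\sum_ir_i^d=R^d\sum_ie(x_i)^\kappa\rho_i^d\leq A_0\,\cC,\qquad A_0:=CR^dh^{-n}.
\end{equation}

\smallskip\noindent
{\em Step 2: Concentration of the defect.} Let $\sigma=b(p-1)=(n-2)p-n>0$ and
$$\omega=\mu_i\big((h\rho_i)^{-2}t_i^{2-n}+r_i^\sigma t_i^{-n-\sigma}\big)\ \text{ on }Q_i,\qquad\|F\|=\esssup|F|/\omega .$$
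Then $\int_{Q_i}\omega\leq C\mu_i$ and $\omega\geq c\mu_i(h\rho_i)^{-n}$ on $Q_i$. In particular $\|g\|\leq Ch^n$.

Let $\phi_i$ be the multiple of the characteristic function of $B_{r_i/2}(x_i)$ with integral one. Let $\zeta_i\in C_c^\infty(B_{\rho_i}(x_i))$ be a standard cut-off function equal to $1$ on $B_{\rho_i/2}(x_i)$. Given $F$, put $c_i=\int_{Q_i}F$, let $N_i$ be the Newtonian potential of $F1_{Q_i}-c_i\phi_i$, and set $TF=\sum_i\zeta_iN_i$. Then
$$-\Delta TF=F-\sum_ic_i\phi_i-\mathcal RF,\qquad\mathcal RF:=\sum_i(2\nabla\zeta_i\cdot\nabla N_i+N_i\Delta\zeta_i).$$
Suppose $\|F\|\leq1$. The source of $N_i$ has mean zero, so
$$|N_i|\leq C\mu_it_i^{2-n}\min\{1,h\rho_i/t_i\},\qquad|\nabla N_i|\leq C\mu_ih\rho_i^{1-n}\ \text{ where }\nabla\zeta_i\neq0.$$
A point of $Q_j$ lies in the support of at most $Ch^{-n}$ of the $\zeta_i$, and for these $\rho_i\approx\rho_j$, $\mu_i\approx\mu_j$. Comparing the sum over $i\neq j$ with an integral we find, on $Q_j$,
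$$|TF|\leq C\mu_j\big(t_j^{2-n}+h^{1-n}\rho_j^{2-n}\big)\leq Ch^{-1}\mu_jt_j^{2-n},\qquad|\mathcal RF|\leq Ch\,\omega .$$
Let $\mathcal N(v)=\Gamma(f(u+v)-f(u))-Vv$. We have $|u|^{p-1}\leq\rho^{-2}$ and $\mu_j^{p-1}=(r_j/R)^\sigma$. Hence for $\|F\|,\|F'\|\leq1$
$$\|\mathcal N(TF)-\mathcal N(TF')\|\leq C(h+h^{-p}R^{-\sigma})\|F-F'\| .$$
For small $h$ and large $R$ the map $F\mapsto-g+\mathcal N(TF)+\mathcal RF$ is thus a contraction of the unit ball, and its fixed point satisfies $\|F\|\leq Ch^n$. With $v=TF$ and $\hat u=u+v$ we get
\begin{equation}\label{vbound}
g[\hat u]=-\sum_ic_i\phi_i,\qquad|v|\leq Ch^{n-1}\mu_it_i^{2-n}\ \text{ on }Q_i .
\end{equation}
In particular $|\hat u|\leq\eps_1t_i^{-a}$ on $Q_i$, where $\eps_1=C(h^a+R^{-b})$ is as small as we wish.

\smallskip\noindent
{\em Step 3: Near $x_i$ the function $\hat u$ is almost radial.} Since $a+1>b$, we can fix $\lambda\in(0,1)$ with $\iota:=(a+1-\lambda)/b>1$. Move $x_i$ to the origin. For a unit vector $\nu$ let $z(x)=\hat u(x)-\hat u(x-2(x\cdot\nu)\nu)$. As $\phi_i$ is radial,
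$$|\Delta z|\leq p\eps_1^{p-1}|x|^{-2}|z|+C\tau|x|^{-a-2}\quad\text{in }B_{h\rho_i}.$$
On $|x|=h\rho_i/2$ interior gradient estimates give $|z|\leq C(h\rho_i)^{-a-1}|x\cdot\nu|$. In the half ball $\{x\cdot\nu>0,\ |x|<h\rho_i/2\}$ consider
$$\Psi=C_1(h\rho_i)^{\lambda-a-1}(x\cdot\nu)|x|^{-\lambda}+C_1\tau|x|^{-a}.$$
Applying $-\Delta$ multiplies the two summands by $\lambda(n-\lambda)|x|^{-2}$ and $ab|x|^{-2}$ respectively. For small $\eps_1$ and large $C_1$, the function $\Psi$ is therefore a positive strict supersolution. It dominates $|z|$ on the boundary and near the origin. The maximum principle, applied to $\pm z/\Psi$, yields $|z|\leq\Psi$.

Any two points of a sphere are related by a reflection. So the oscillation of $\tilde u=r_i^a\hat u(r_i\,\cdot)$ on each sphere of radius between $\frac12$ and $4$ is at most
$$\delta:=C(h,R)\,e_0^{\iota},$$
provided $\tau\leq e_0^\iota$. For $\frac12<|x|<4$ we have $|\tilde u|\leq C\eps_1$ and $-\Delta\tilde u=f(\tilde u)+O(\tau)$. By interior estimates $\tilde u$ is within $C\delta$ of its spherical mean in $C^1(\overline{B_2}\setminus B_1)$, and the mean solves the radial equation up to an error $C\delta$.

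Fix a finite subset $\mathcal U_0\subset\mathcal U$ whose Cauchy data at $|x|=1$ are $\delta$-dense in those of $\mathcal U$. By continuous dependence there is $U\in\mathcal U_0$ with $\|\tilde u-U\|_{C^1(\overline{B_2}\setminus B_1)}\leq C\delta$.

\smallskip\noindent
{\em Step 4: Filling in.} For each $U\in\mathcal U_0$ fix $W$ and a gauge according to Proposition~\ref{Prop fill} with $\eta=\delta$. Let $\chi$ be a cut-off function with $\chi=0$ in $B_1$ and $\chi=1$ outside $B_2$. We obtain $u'$ from $\hat u$ by replacing, for every $i$, the function $\tilde u$ on $B_3$ by $\chi\tilde u+(1-\chi)W$.

With the gauge $\rho'$ belonging to $W$, the new function is bounded by $\rho'^{-a}$. Its defect is $G+O(C_W\tau)$ in $B_1$, is $O(\delta)$ in $B_2\setminus B_1$, and vanishes outside $B_2$. Because $\rho'\geq c_0$ near the annulus, its size is at most $C\delta+C_W\tau$, and $\cC_i\leq C\delta^\kappa+C_W\tau^\kappa$. Since $\iota>1$, we can fix $e_0$ so small that $C\delta\leq e_0/2$ and $C\delta^\kappa\leq1/(4A_0)$. There are only finitely many $W$, so we can then fix $\tau$ such that the size is at most $e_0$ and $\cC_i\leq1/(2A_0)$. Now \eqref{sumr} gives (i).

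By \eqref{vbound} and $(n-2)q>n$ we have $\int_{Q_i}|v|^q\leq Cr_i^d$, and $\|\Delta(\zeta_iN_i)\|_{L^1}\leq C\mu_i$. The $i$-th replacement changes $\hat u$ by a compactly supported function $\psi_i$ with $\|\psi_i\|^q_{L^q}+\|\Delta\psi_i\|_{L^1}\leq C_Wr_i^d$. As $\mu_i\leq r_i^d$, (ii) follows from \eqref{sumr}. Finally, \eqref{vbound} gives $|u'-u|\leq Ch\,e\rho^{-a}$ on $Q_i\setminus B_{h\rho_i/2}(x_i)$. This proves (iii) if $Ch\leq\eps_*$.
\end{proof}

\subsection{Exact solutions and genericity}

\begin{proposition}\label{Prop local}
Let $u_0$ be a distributional solution of \eqref{NLS} which is bounded on a ball $B\subset\Omega$, and let $\eps>0$. Then there is a distributional solution $u$ which equals $u_0$ outside $B$, is not essentially bounded on $B$, and satisfies $\|u-u_0\|_{L^q}<\eps$.
\end{proposition}

\begin{proof}
Fix $\varphi\in C_c^\infty(B_2)$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $B_1$. Put $C_2=\|\Delta\varphi\|_\infty+2p+1$, and take $e_0,\tau$ from Proposition~\ref{Prop step} with $\eps_*=5^{-a}/(2C_2)$. Let $x_0$ be the centre of $B$. After passing to $\Gamma(x_0)^{1/(p-1)}r^au_0(x_0+r\,\cdot)$ with small $r$, we may assume by (H1), (H2) that $\overline{B_3}\subset B$, that \eqref{tau} holds, and that $|u_0|\leq\frac12$ in $B_3$.

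Let $u_1=u_0+s\varphi$ and $\rho=\frac1{10}(3-|x|)$. For small $s>0$ the pair $(u_1,\rho)$ is admissible, with size at most $C_2s$ and cost $\cC\leq Cs^\kappa$. Apply Proposition~\ref{Prop step} to obtain $u_2$. Then apply it in each of the new balls to obtain $u_3$, and so on. By (i), (ii) and \eqref{L1cost},
$$\|u_{j+1}-u_j\|_{L^q}^q\leq2^{1-j}A\,\cC,\qquad\|g[u_j]\|_{L^1(\R^n)}\leq2^{1-j}\cC,$$
where $g[u_j]$ is understood as a distribution on $\R^n$. Hence $u_j-u_0$ converges in $L^q$. Since $q>p$, the limit $u$ of the $u_j$ is a distributional solution, and $\|u-u_0\|_{L^q}\to0$ as $s\to0$.

On the set in (iii), formed in the first step, we have $u=u_2\geq u_0+s/2$. So $u\neq u_0$. If $u$ were bounded on $B$, the compactly supported function $u-u_0$ would satisfy $|\Delta(u-u_0)|\leq C|u-u_0|$ in $\R^n$. It would then vanish by unique continuation, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm flex}]
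Since $q\geq p$, the set $\mathcal S$ is closed in $u_0+L^q(\R^n)$. For a ball $B\subset\Omega$ and $j\in\N$, the set $\{u\in\mathcal S:|u|\leq j\text{ a.e.\ on }B\}$ is closed. It has empty interior by Proposition~\ref{Prop local}; if $q=p$ we use that proposition with a larger exponent and H\"older's inequality. Let $B$ run through the balls in $\Omega$ with rational centre and radius. The complement of the union of these sets is $\{u\in\mathcal S:\Sing(u)\supset\overline\Omega\}$, and Baire's theorem applies. The last assertion is the case $u_0=0$.
\end{proof}

\section{Proof of Theorem \ref{Thm rigid}}\label{sec rigid}

\subsection{Proof of (1)}
We have $-\Delta u=Pu$ with $P=\Gamma|u|^{p-1}-V\in L^{n/2}_{loc}$, and $u\in L^s_{loc}$ for some $s>\frac n{n-2}$. Let $B$ be a ball, $\zeta\in C_c^\infty(B)$, and let $\mathcal I$ denote the Newtonian potential. Then
$$\zeta u=\mathcal I(P1_B\,\zeta u)+\mathcal I\big(u\Delta\zeta-2\dv(u\nabla\zeta)\big).$$
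The last term lies in $L^{s'}(B)$ for every finite $s'>s$ with $\frac1{s'}\geq\frac1s-\frac1n$. If $B$ is small, the Hardy--Littlewood--Sobolev inequality shows that $v\mapsto\mathcal I(P1_Bv)$ is a contraction on $L^s(B)$ and on $L^{s'}(B)$. Hence $u\in L^{s'}_{loc}$. After finitely many steps $Pu\in L^t_{loc}$ for some $t>\frac n2$, so $u$ is locally bounded. \qed

\subsection{Proof of (2)}
If $u\in L^q_{loc}$ with $q>p$, then $u\in W^{2,q/p}_{loc}$, and $\nabla u\in L^{2q/(p+1)}_{loc}$ by the Gagliardo--Nirenberg inequality. For $q=\frac{3p+1}2$ the exponents $\frac qp$ and $\frac{2q}{p+1}$ are conjugate, and $u\in H^1_{loc}\cap L^{p+1}_{loc}$. The mollifications $u_\eps$ of $u$ therefore satisfy
$$\dv\Big(\nabla u_\eps\otimes\nabla u_\eps-\Big(\frac{|\nabla u_\eps|^2}2-\frac{|u_\eps|^{p+1}}{p+1}\Big)\mathrm{Id}\Big)=(\Delta u_\eps+f(u_\eps))\nabla u_\eps\to0$$
in $L^1_{loc}$. So the same tensor formed with $u$ is divergence free, which is the definition of stationarity. A stationary solution in $H^1\cap L^{p+1}$ with $p>\frac{n+2}{n-2}$ is continuous outside a closed set of Hausdorff dimension at most $n-m$. This is Pacard's theorem \cite{Pac2}; for solutions of either sign see \cite[Section~1]{FWZ}. \qed

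\section{Appendix A}

The proof of Proposition~\ref{Prop fill} uses one lemma on radial solutions and two formal expansions.

\begin{lemma}\label{Lem ODE}
Let $\nu,\mu\in\R$. Every solution of
\begin{equation}\label{EF}
v''-\nu v'-\mu v+f(v)=0
\end{equation}
is global. Either $v$ and $v'$ are bounded on $[0,\infty)$, or $\nu>0$ and the following holds. The positive zeros $t_1<t_2<\dots$ of $v$ tend to $\infty$. The numbers $P_k=|v'(t_k)|$ satisfy $P_{k+1}/P_k\to1$ and $\log P_k\approx t_k$ for large $k$. On $[0,t_k]$ the quantities
$$|v|+|v'|+|v''|,\qquad(|v'|+|v''|)^{-1},\qquad\dist(t,\{v=0\})/|v(t)|$$
and the inverse distances between zeros are at most $P_k^C$ for large $k$.
\end{lemma}

\begin{proof}
The energy $H=\frac12v'^2-\frac\mu2v^2+\frac1{p+1}|v|^{p+1}$ satisfies $H'=\nu v'^2$ and $v'^2\leq2H+C$. So solutions are global and $H$ grows at most exponentially. If $H$ is bounded above, so are $|v|$ and $|v'|$. Otherwise $\nu>0$ and $H\nearrow\infty$. Put $\lambda=H(t_0)^{1/m}$. As $t_0\to\infty$, the functions $\lambda^{-a}v(t_0+\cdot/\lambda)$ converge in $C^2_{loc}$, along subsequences, to translates of the periodic solution of $w''+f(w)=0$ with energy $1$. In particular $H(t+1)-H(t)\geq cH(t)$ for large $t$. All assertions follow from this convergence and from $P_k^2=2H(t_k)$.
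\end{proof}

\subsection*{Thin layers}
Let $w$ be the positive solution of $w''+w^p=0$ on $(0,\pi)$ with $w(0)=w(\pi)=0$. Let $\theta$ be a smooth function with $E:=|\nabla\theta|>0$. An \emph{expression of order $j$} is a finite sum of terms
$$\varphi(\nabla\theta/E)\prod_iE^{-|\alpha_i|}\partial^{\alpha_i}\theta,\qquad\varphi\text{ smooth},\quad|\alpha_i|\geq2,\quad\sum_i(|\alpha_i|-1)=j.$$
The operators $E^{-1}\partial_i$ raise the order by one. The quantity
$$\cP[\theta]=E^{-m}\dv(E^{m-2}\nabla\theta)$$
has order one, and $\cP[\ell\theta]=\ell^{-1}\cP[\theta]$ for $\ell>0$.

\begin{lemma}\label{Lem layer}
Let $J\geq2$. There is a function $Y(x,s)=E^a\big(w(s)+\sum_{j=1}^JY_j(x,s)\big)$, where $Y_j$ is a finite sum of expressions of order $j$ multiplied by functions in $C^2[0,\pi]$ vanishing at $0$ and $\pi$, with the following properties.
\begin{enumerate}
\item[(i)] Suppose $E^{-|\alpha|}|\partial^\alpha\theta|\leq\delta^{|\alpha|-1}$ for $2\leq|\alpha|\leq J+3$, with $\delta$ small. Then for every constant $\theta_0$ the function $u=Y(x,\theta(x)-\theta_0)$ satisfies $|\Delta u+f(u)|\leq C_JE^{a+2}\delta^{J+1}$ where $0<\theta-\theta_0<\pi$.
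\item[(ii)] $Y_s(x,0)+Y_s(x,\pi)=c_*E^a(\cP[\theta]+S[\theta])$, where $c_*>0$ and $S[\theta]$ is a sum of expressions of orders $2,\dots,J$.
\end{enumerate}
The construction commutes with orthogonal changes of variables.
\end{lemma}

\begin{proof}
We have $\Delta u=E^2Y_{ss}+2\nabla\theta\cdot\nabla_xY_s+\Delta\theta\,Y_s+\Delta_xY$. The quotients $Y_j/w$ are continuous on $[0,\pi]$, so we may expand $f(Y)=E^{a+2}w^p(1+\sum Y_j/w)^p$ in a Taylor series. The terms of order $j$ give an equation $\partial_s^2Y_j+pw^{p-1}Y_j=F_j$, where $F_j$ is continuous in $s$ and determined by $Y_1,\dots,Y_{j-1}$.

The Dirichlet problem for this equation is uniquely solvable, because the solution $aw+sw'$ of the homogeneous equation vanishes at $0$ but not at $\pi$. This defines the $Y_j$ and gives (i); equivariance follows from uniqueness. For $j=1$ we have
$$F_1=-E^{-a-2}(2\nabla\theta\cdot\nabla E^a+E^a\Delta\theta)\,w'=-\cP[\theta]\,w',$$
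since $2a=m-2$. Multiplying by $w'$ and integrating yields
$$w'(0)\big(\partial_sY_1(x,0)+\partial_sY_1(x,\pi)\big)=\cP[\theta]\int_0^\pi w'^2\,ds .$$
As $w'(0)+w'(\pi)=0$, this proves (ii).
\end{proof}

\subsection*{Thin tubes}
Write $x=(y,z)\in\R^{n-1}\times\R$ and $r=|y|$. Let $w_*$ be the radial solution of $-\Delta w_*=f(w_*)$ in $\R^{n-1}$ with $w_*(0)=1$. Then $v(t)=e^{at}w_*(e^t)$ solves \eqref{EF} with $\nu=m-n+1>0$. Its energy increases strictly from $H(-\infty)=0$, while all equilibria have $H\leq0$. By LaSalle's principle $v$ cannot stay bounded together with $v'$, so the second alternative of Lemma~\ref{Lem ODE} holds. From now on $t_k$ and $P_k$ refer to this $v$.

\begin{lemma}\label{Lem tube}
For every $I\geq2$ there is $C_I$ such that the following holds for large $k$. Let $R(z)>0$ be smooth with $|R^{i-1}R^{(i)}|\leq\delta^i$ for $1\leq i\leq I+2$, where $\delta\leq P_k^{-C_I}$. Then there is a $C^2$-function $u$ on $\{r\leq R(z)\}$ with
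\begin{gather*}
|u|+R|\nabla u|\leq P_k^{C_I}R^{-a},\qquad|\Delta u+f(u)|\leq P_k^{C_I}\delta^{I+1}R^{-a-2},\\
u=0,\quad u_r=P_kR^{-a-1}(1+Q)\qquad\text{for }r=R(z).
\end{gather*}
Here $Q$ is a polynomial of degree at most $I$, without constant term, in the quantities $R^{i-1}R^{(i)}$, $1\leq i\leq I$. Its coefficients depend only on $k,I$ and are bounded by $P_k^{C_I}$.
\end{lemma}

\begin{proof}
Call a quantity \emph{moderate} if it is bounded by a power of $P_k$ independent of $k$. Let $w_k(\xi)=\pm e^{at_k}w_*(e^{t_k}\xi)$ for $0\leq\xi\leq1$, with the sign chosen so that $w_k'(1)=P_k$.

We first show that $L_k=\Delta_{\R^{n-1}}+f'(w_k)$, acting on radial $C^2$-functions vanishing at $\xi=1$, has a moderate inverse defined on $C[0,1]$. The linearization of \eqref{EF}, written as a first order system, has the solution $(v',v'')$. By Lemma~\ref{Lem ODE} its length and the inverse of its length are moderate on $[0,t_k]$. In the frame formed by this vector and its rotation by $\frac\pi2$ the system is triangular, and the Wronskian is a multiple of $e^{\nu t}$. So the fundamental matrix and its inverse are moderate on $[0,t_k]$. The range $t\leq0$ corresponds to a fixed regular problem. Thus the solution of $L_k\psi=F$ with $\psi(0)=\psi'(0)=0$ is moderate if $\|F\|_\infty\leq1$. The boundary value is corrected by a multiple of $aw_k+\xi w_k'$, which equals $P_k$ at $\xi=1$.

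Since $f$ is not smooth at $0$, we let the nodal radii move. Let $\xi_l$ be the zeros of $w_k$ in $(0,1)$. Choose cut-off functions $\chi_l$ with disjoint supports in $(0,1)$ and moderate derivatives, equal to $1$ near $\xi_l$. Let $\mathcal X$ be the space of pairs $\mathbf y=(\psi,(h_l))$, where $h_l\in\R$ and $\psi$ is a radial $C^2$-function vanishing at $1$ and at all $\xi_l$. For small $\mathbf y=\mathbf y(z)$ put
$$\Xi=\mathrm{id}+\sum_lh_l\chi_l,\qquad Z=(w_k+\psi)\circ\Xi^{-1},\qquad u=R^{-a}Z(r/R,z).$$
Then $R^{a+2}(\Delta u+f(u))$, evaluated at $r=R\,\Xi(\xi)$, has the form $\mathcal F(\mathbf y)+\mathcal G$. Here $\mathcal F(\mathbf y)=(\Delta_{\R^{n-1}}Z+f(Z))\circ\Xi$. The term $\mathcal G$ comes from $\partial_z^2u$. It is a sum of terms which are linear in $((R\partial_z)^2\mathbf y,RR'')$ or quadratic in $(R\partial_z\mathbf y,R')$, with coefficients depending on $\mathbf y$.

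We have $f(w_k+\psi)=f(w_k)(1+\psi/w_k)^p$, and $\psi\mapsto\psi/w_k$ has moderate norm into $C[0,1]$. Hence $\mathcal F$ and the coefficients of $\mathcal G$ are smooth on a ball of radius $P_k^{-C}$ in $\mathcal X$, with moderate derivatives of each order. Moreover $\mathcal F(0)=0$, and
$$\mathcal F'(0)\mathbf y=L_k\Big(\psi-w_k'\sum_lh_l\chi_l\Big)$$
has a moderate inverse.

Give $R^{i-1}R^{(i)}$ the weight $i$, so that $R\partial_z$ raises weights by one. We can then solve successively for $\mathbf y=\sum_{j=2}^I\mathbf y_j$ so that all terms of weight at most $I$ cancel. Each $\mathbf y_j$ is a sum of monomials of weight $j$ multiplied by moderate elements of $\mathcal X$. Taylor's formula gives the estimates, and $Q=\psi_\xi(1)/P_k$.
\end{proof}

\section{Appendix B}

\subsection{The capacitary potential of a segment}
In this subsection and the next we assume $n-1<m<n$, and put
$$\beta=\frac{m-n+1}{m-1},\qquad\gamma=\frac{n-m}{m-1}.$$
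Let $\ee$ be the unit vector in the $z$-direction and $K$ the segment from $-\ee$ to $\ee$. Set $d_K=\dist(\cdot,K)$ and $D=\dist(\cdot,\{\pm\ee\})$. Since $m>n-1$, all points of $K$ are regular for the $m$-Laplacian, see \cite{HKM}. So there is a unique continuous function $\Theta$ which is $m$-harmonic in $\R^n\setminus K$, vanishes on $K$ and tends to $1$ at infinity. It depends only on $r$ and $|z|$. Put $\Phi=\Theta(1-\Theta)$.

\begin{lemma}\label{Lem Theta}
$\Theta$ is smooth in $\R^n\setminus K$, and:
\begin{enumerate}
\item[(i)] $1-\Theta=c_\infty|x|^{-\gamma}(1+o(1))$ as $|x|\to\infty$, with $c_\infty>0$, and this may be differentiated.
\item[(ii)] $|\nabla\Theta|\approx\Phi/d_K$ and $|\partial^\alpha\Theta|\leq C_\alpha\Phi\,d_K^{-|\alpha|}$ for $|\alpha|\geq1$.
\item[(iii)] For $|x|\leq10$ we have $(x-x')\cdot\nabla\Theta\geq c\,\Theta$ for all $x'\in K$, and
$$c\,d_K^C\leq\Theta\leq Cd_K^c,\qquad c\Big(\frac{d_K}D\Big)^C\leq\frac{\Theta(x)}{\Theta((1+D)\ee)}\leq C\Big(\frac{d_K}D\Big)^c .$$
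\end{enumerate}
\end{lemma}

\begin{proof}
The arguments are standard, cf.\ \cite{KV,Lew}. By comparison with multiples of $|x|^{-\gamma}$, the function $t^\gamma\max_{|x|=t}(1-\Theta)$ is nonincreasing for $t>1$ and has a limit $c_\infty>0$. By interior $C^{1,\alpha}$-estimates, $t^\gamma(1-\Theta(t\,\cdot))$ converges along subsequences to an $m$-harmonic function which touches $c_\infty|x|^{-\gamma}$ from below. The latter has no critical points, so the two agree by the strong maximum principle. This gives (i).

Take a large ball $B$ and $x'\in K$. For $t>1$ close to $1$, the function $\Theta(x'+t(x-x'))$ is $m$-harmonic and positive in $B\setminus K$. By (i) it is at least $(1+c(t-1))\Theta$ on $\partial B$, hence also in $B$. Letting $t\to1$ gives $(x-x')\cdot\nabla\Theta\geq c\,\Theta$ in $B\setminus K$. Together with (i) this shows $|\nabla\Theta|\geq c\Phi/d_K$. The opposite bound follows from Harnack's inequality and the interior gradient estimate for $\Theta$ and $1-\Theta$. Schauder theory then gives (ii).

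Along rays normal to $K$ we now have $c\leq\partial\log\Theta/\partial\log d_K\leq C$. Integration and Harnack's inequality complete the proof of (iii).
\end{proof}

We also need derivatives along $K$. Let $X=\chi(|x|)(1-z^2)\partial_z$, where $\chi$ is a cut-off function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The flow of $X$ preserves $K$. Our functions will depend on a large parameter $\ell$. For a positive weight $\mu$ we write $v\in\cO(\mu)$ on a given set if
$$|\partial^\alpha X^jv|\leq C_{\alpha,j}\,(\log\ell+|\log d_K|)^{C_{\alpha,j}}\,\mu\,d_K^{-|\alpha|}\qquad\text{for all }\alpha,j,$$
with constants independent of $\ell$. We write $v\in\cO_0(\mu)$ if this holds for $j=0$. Weights multiply under products, and $\partial_i$ maps $\cO(\mu)$ into $\cO(\mu/d_K)$. If $v\in\cO(\mu)$ and $v\geq c\mu$, then $v^t\in\cO(\mu^t)$ for $t\in\R$.

Let $L$ be the linearization of $\cP$ at $\Theta$, and let $\mathcal T=\{0<r<1-|z|\}$.

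\begin{lemma}\label{Lem linear}
We have $X\Theta\in\cO(\Phi)$ and $\nabla\Theta\in\cO(\Phi/d_K)$. For every $F=F(r,z)\in\cO(1/\Phi)$ there is a unique $\psi\in\cO(\Phi)$ with $L\psi=F$ in $\R^n\setminus K$. In $\mathcal T$,
\begin{equation}\label{quasi}
\begin{gathered}
r\Theta_r-\beta\Theta\in\cO(\Theta r/D),\\
r\psi_r-\beta\psi-\frac1{m-1}\int_0^rt\,(\Theta_r^2F)(t,z)\,dt\in\cO(\Theta r/D).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The operator $L$ has no term of order zero, and $L(h\circ\Theta)=(m-1)h''\circ\Theta$. On each ball $B_{d_K(x)/2}(x)$, rescaled to unit size, $\Phi^2L$ is uniformly elliptic with uniformly smooth coefficients. Let $h(0)=h(1)=0$ and
$$h''(t)=-\frac{(\log\ell+|\log(t(1-t))|)^j}{t(1-t)} .$$
Then $0\leq h\circ\Theta\leq C(\log\ell+|\log d_K|)^{j+1}\Phi$. We use this barrier, exhaustion and Schauder estimates. For $F\in\cO_0(1/\Phi)$ they give a unique solution of $L\psi=F$ tending to zero at $K$ and at infinity, and $\psi\in\cO_0(\Phi)$.

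Lemma~\ref{Lem Theta}(iii) with $x'=\pm\ee$ gives $|(1-z^2)\Theta_z|\leq Cr\Theta_r$ for $|z|\leq1$, $r\leq3$. For $|z|\geq1$ we have $|1-z^2|\leq Cd_K$ on the support of $X$. Hence $|X\Theta|\leq C\Phi$. Applying $X$ to $\cP[\Theta]=0$ gives $L(X\Theta)\in\cO_0(1/\Phi)$, so $X\Theta\in\cO_0(\Phi)$ by Schauder estimates.

Now suppose that $v\in\cO_0(\Phi)$ and that $Lv$, $XLv\in\cO_0(1/\Phi)$. The difference quotients $v_t$ of $v$ along the flow of $X$ tend to zero at $K$ and at infinity. Because $X\Theta\in\cO_0(\Phi)$, the functions $Lv_t$ are bounded in $\cO_0(1/\Phi)$ uniformly in $t$. Hence $Xv\in\cO_0(\Phi)$. Apart from $X^jF$, the expressions for $L(X^j\Theta)$ and $L(X^j\psi)$ involve only lower powers of $X$ applied to $\Theta$ and $\psi$, and further powers of $X$ applied to $\Theta$ in the second case. Induction, first for $\Theta$ and then for $\psi$, gives $X^j\Theta,X^j\psi\in\cO_0(\Phi)$ for all $j\geq1$.

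In $\mathcal T$ we have $\Theta_r\approx\Theta/r$ and $D\approx1-z^2$. So a $z$-derivative is smaller than an $r$-derivative by a factor $r/D$. Since $n-2=(m-1)(1-\beta)$, the equation $\cP[\Theta]=0$ gives $r\Theta_{rr}+(1-\beta)\Theta_r\in\cO(\Theta/D)$. Using this, $L\psi=F$ gives
$$r\psi_{rr}+(1-\beta)\psi_r-\frac{r\Theta_r^2F}{m-1}\in\cO(\Theta/D).$$
Integration from $r=0$ yields \eqref{quasi}.
\end{proof}

\subsection{The phase}
Let $U\in\mathcal U$. The function $e^{-at}U(e^{-t})$ solves \eqref{EF} with $\nu=n-m$. In this subsection we assume that the second alternative of Lemma~\ref{Lem ODE} holds for it. Let $\varrho_l\searrow0$ be the zeros of $U$ in $(0,1)$, and $P_l'=\varrho_l^{a+1}|U'(\varrho_l)|$.

We use parameters $0<2\eps'\leq\eps\leq\frac12$ and $I,J\in\N$, to be fixed at the end, and let $k\to\infty$. Define $\Lambda$, and choose $l$ and $\Lambda_1\in[\Lambda,2\Lambda]$, such that
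\begin{equation}\label{Lambda}
P_k=w'(0)(\beta\Lambda)^{a+1},\qquad P_l'=w'(0)(\gamma\Lambda_1)^{a+1}.
\end{equation}
This is possible because $P'_{l+1}/P'_l\to1$. Let $\ell_0$ be the least element of $\Lambda+\pi\N$ above $\Lambda^{1/\eps'}$, and let
$$\ell=\ell_0+s\Lambda_1,\qquad1.1^{-\gamma}\leq s\leq1.1^\gamma .$$
Define $D_0$ and $R_1$ by
$$\ell_0\Theta((1+D_0)\ee)=\ell_0^\eps,\qquad c_\infty\ell_0R_1^{-\gamma}=\Lambda_1 .$$
Then $\ell^{-C}\leq D_0\leq\ell^{-c}$ and $2\ell^{1/(2\gamma)}\leq R_1\leq\ell^{1/\gamma}$ for large $k$.

Below, exponents called $c,C,c_j,C_j$ in powers of $\ell$ or $\Lambda$ depend only on $n,p,q$; the constant $C_I$ of Lemma~\ref{Lem tube} is the only exception. Multiplicative constants and powers of $\log\ell$ may depend on all the parameters, but not on $k$ and $s$.

By Lemma~\ref{Lem Theta}(iii) there is $c_1\in(0,1)$ such that
\begin{equation}\label{thin}
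d_K/D\leq\delta^2,\quad\delta:=\ell^{-c_1\eps},\qquad\text{where }\ \ell_0\Theta\leq4\Lambda\ \text{ and }\ D\geq D_0/4 .
\end{equation}
In particular this set, apart from $K$, lies in $\mathcal T$. We take $\eps'$ so small, depending on $\eps$ and $I$, that
\begin{equation}\label{epsprime}
\Lambda P_k^{C_I}\leq\delta^{-1/2}.
\end{equation}
For $2\leq t\leq3$ put
$$\Sigma_t=\{\ell_0\Theta\geq\Lambda/t,\ D\geq D_0/t,\ |x|\leq tR_1^2\},\qquad Z_t=\{|z|\leq1-D_0/t\}.$$
On $\Sigma_3$ we have $\ell^{-C}\leq d_K\leq\ell^C$, so the logarithms in the definition of $\cO$ are powers of $\log\ell$ there.

We look for a phase $\theta=\ell\vartheta$ with $\vartheta=\vartheta(r,z)\in\Theta+\cO(\Phi/\Lambda)$. For such a phase $E\approx\ell\Phi/d_K$ on $\Sigma_3$, and expressions of order $j$ belong to $\cO((\ell\Phi)^{-j})$. Also $\ell\Phi\geq c\Lambda$ on $\Sigma_3\cap B_{3R_1}$. The phase has to satisfy two conditions.

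The first says that neighbouring layers fit together. By Lemma~\ref{Lem layer}(ii), for $|x|\leq2R_1$ this is the vanishing of
$$\fm[\vartheta]=\cP[\vartheta]+\chi(|x|/R_1)\,\ell\,S[\ell\vartheta].$$

The second says that the first layer fits the tube. For $z\in Z_3$ define $R(z)$ by $\theta(R(z),z)=\Lambda$. By \eqref{thin} and implicit differentiation, $R^{i-1}R^{(i)}\in\cO(\delta^{2i})$. Here, for functions of $z$, the class $\cO$ refers to the derivatives $X^j$. So Lemma~\ref{Lem tube} applies to $R$. The $r$-derivatives of the functions in Lemmas~\ref{Lem layer} and \ref{Lem tube} agree on $r=R(z)$ if
$$Y_s(x,0)\,\theta_r=P_kR^{-a-1}(1+Q).$$
On this surface $E=\theta_r(1+R'^2)^{1/2}$. By \eqref{Lambda} the condition is therefore the vanishing of
$$\fb[\vartheta]=\bigg[\frac{r\vartheta_r}{\beta\vartheta}-\bigg(\frac{1+Q}{(1+R'^2)^{a/2}\big(1+\sum_j\partial_sY_j(x,0)/w'(0)\big)}\bigg)^{\frac1{a+1}}\bigg]_{r=R(z)} .$$

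\begin{lemma}\label{Lem phase}
There is $\vartheta\in\Theta+\cO(\Phi/\Lambda)$, depending continuously on $s$ in $C^\infty_{loc}(\R^n\setminus K)$, such that
$$\fm[\vartheta]\in\cO(\Lambda^{-J}/\Phi)\ \text{ on }\Sigma_2,\qquad\fb[\vartheta]\in\cO(\Lambda^{-J})\ \text{ on }Z_2 .$$
If $\eps'$ is small and $\Lambda^{J-1}\geq R_1$, then the radial function $\bar\theta(x)=\theta(|x|\ee)$ satisfies
\begin{equation}\label{radial}
R_1^{|\alpha|}|\partial^\alpha(\theta-\bar\theta)|\leq\ell^{-c_2}\qquad\text{for }\tfrac12R_1\leq|x|\leq2R_1,\ |\alpha|\leq J+3 .
\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1: Linearization.} On $\Sigma_3$ the term $\chi\ell S$ lies in $\cO(\ell(\ell\Phi)^{-2})$ and is supported where $\ell\Phi\geq c\Lambda$. So it lies in $\cO(\Lambda^{-1}/\Phi)$. By \eqref{quasi}, \eqref{thin} and \eqref{epsprime}, the quantities
$$\frac{r\vartheta_r}{\beta\vartheta}-1,\qquad Q,\qquad R'^2,\qquad\partial_sY_j(x,0)$$
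lie in $\cO(\Lambda^{-1})$ on $r=R(z)$, and the first and last do so also where $\ell_0\Theta\approx\Lambda$. In particular $\fm[\Theta]\in\cO(\Lambda^{-1}/\Phi)$ and $\fb[\Theta]\in\cO(\Lambda^{-1})$.

Replace $\vartheta$ by $\vartheta+\psi$, where $\psi\in\cO(\Lambda^{-i}\Phi)$ and $i\geq1$. Then $R$ changes by $\cO(\Lambda^{-i}R)$. Each factor in $S$, $Y_j$ and $Q$ changes by $\Lambda^{-i}$ times its own weight. Hence
\begin{equation}\label{lin}
\begin{gathered}
\fm[\vartheta+\psi]-\fm[\vartheta]-L\psi\in\cO(\Lambda^{-i-1}/\Phi),\\
\fb[\vartheta+\psi]-\fb[\vartheta]-\mathcal B\psi\in\cO(\Lambda^{-i-1}),\qquad\mathcal B\psi:=\frac{r\psi_r-\beta\psi}{\beta\Theta}\Big|_{r=R(z)} .
\end{gathered}
\end{equation}

\smallskip\noindent
{\em Step 2: Iteration.} Suppose that $\fm[\vartheta]\in\cO(\Lambda^{-i}/\Phi)$ on $\Sigma_t$ and $\fb[\vartheta]\in\cO(\Lambda^{-i})$ on $Z_t$. Let $2\leq t'<t$. Choose cut-off functions $\chi_1(x)$, $\chi_2(z)$ of class $\cO(1)$, independent of $s$, supported in $\Sigma_t$, $Z_t$ and equal to $1$ on $\Sigma_{t'}$, $Z_{t'}$. Fix $\omega\in C_c^\infty(\frac18,\frac14)$ with $\int\omega=m-1$. By Lemma~\ref{Lem linear} there are $\psi_1,\psi_2\in\cO(\Lambda^{-i}\Phi)$ with
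\begin{gather*}
L\psi_1=-\chi_1\fm[\vartheta],\\
L\psi_2=\phi(z)\,\omega(\ell_0\Theta/\Lambda)/\Theta,\qquad\phi:=-\chi_2\,(\fb[\vartheta]+\mathcal B\psi_1).
\end{gather*}
The second source vanishes on $\Sigma_3$. In \eqref{quasi} for $\psi_2$ we use $r\Theta_r/\Theta\in\beta+\cO(\delta)$ and substitute $\Theta$ as variable of integration. This gives
$$\mathcal B\psi_2\in\frac{\Lambda\,\phi(z)}{\ell_0\Theta(R(z),z)}+\cO(\Lambda^{-i}\delta)\subset\phi(z)+\cO(\Lambda^{-i-1}).$$
By \eqref{lin}, the function $\vartheta+\psi_1+\psi_2$ satisfies our hypothesis with $i+1,t'$ in place of $i,t$. Starting from $\Theta$ and $t=3$, we reach the first assertion after $J-1$ steps. Each step is continuous in $s$.

\smallskip\noindent
{\em Step 3: Symmetry far from $K$.} Let $\vartheta^*$ be the reflection of $\vartheta$ in a hyperplane through the origin, and $v=\vartheta-\vartheta^*$. On the annulus $\mathcal A=\{R_0\leq|x|\leq R_1^2\}$ we have $\cP[\vartheta]-\cP[\vartheta^*]=\tilde Lv$, where $\tilde L$ is linear elliptic without term of order zero. Write $t=|x|$. By Lemma~\ref{Lem Theta}(i), for a large fixed $R_0$ and large $k$, the operator $\tilde L$ is an arbitrarily small relative perturbation of
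$$(c_\infty\gamma)^{-2}\,t^{2\gamma+2}\Big((m-1)\Big(\partial_t^2+\frac{\gamma+1}t\partial_t\Big)+t^{-2}\Delta_{S^{n-1}}\Big).$$
Let $\varphi\geq1$ solve $\Delta_{S^{n-1}}\varphi=-1$ on a hemisphere bounded by the hyperplane, with $\varphi=1$ on the equator. For a small $\nu=\nu(n,p)\in(0,1)$ the function
$$\mu=t^{-\gamma}\big(t^{-\nu}+(t/R_1^2)^\nu\big)\varphi$$
then satisfies $-\tilde L\mu\geq c\mu/\Phi^2$ on one half of $\mathcal A$. Also $\mu/\Phi\geq cR_1^{-\nu}$ there.

Let $A=1+\sup|v|/\mu$ on this half. We have $|v|\leq C\mu$ where $t\approx R_0$ or $t\approx R_1^2$. Moreover $v\in\cO(\Phi)$ and $\Phi/\mu\leq\ell^C$. Interpolation between the sup norm and derivatives of very high order therefore gives $t^{|\alpha|}|\partial^\alpha v|\leq\Lambda^{1/2}A\mu$ for $|\alpha|\leq J+1$ and large $k$. Since $\fm$ commutes with the reflection and $\Lambda^{J-1}\geq R_1$, it follows that
$$|\tilde Lv|\leq C(1+\Lambda^{-1/3}A)\,\mu/\Phi^2 .$$
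As $v=0$ on the hyperplane, the maximum principle yields $A\leq C+C\Lambda^{-1/3}A$. So $A\leq C$. Hence $|\theta-\bar\theta|\leq C\Lambda R_1^{-\nu}$ for $|x|\approx R_1$. Another interpolation gives \eqref{radial} with $c_2=\nu/(4\gamma)$, if $\eps'$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{Prop fill}}
Given a positive function $\sigma\leq|W|^{-1/a}$ which is bounded away from zero, we use the gauge
$$\rho(x)=\min\Big\{\tfrac1{10}(3-|x|),\ \inf_y\big(\sigma(y)+\tfrac1{10}|x-y|\big)\Big\}\leq\sigma(x).$$
We always take $\sigma=\min\{1,|U|^{-1/a}\}$ for $|x|\geq\frac14$. The functions in $\mathcal U$ are uniformly bounded there, so (ii) holds. Suppose that $G'$ is supported in a ball of radius $L_0$, and that $\lambda'\leq\rho\leq\lambda\leq L_0$ on its support. Since $d-n+(a+2)\kappa=-n(1-\kappa)$,
\begin{equation}\label{zone}
\cE_\rho[G']\leq C\lambda^{a+2}\|G'\|_\infty,\qquad\cC_\rho[G']\leq CL_0^n\,\lambda'^{-n(1-\kappa)}\|G'\|_\infty^\kappa .
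\end{equation}

\smallskip\noindent
{\em The bounded case.} Suppose the first alternative of Lemma~\ref{Lem ODE} holds for $e^{-at}U(e^{-t})$. This is always so if $m\geq n$. Then $|U|+|x||\nabla U|\leq C|x|^{-a}$ in $B_1$. Cut $U$ off between the radii $t$ and $2t$. The resulting $W$ has $|G|\leq Ct^{-a-2}$, with support in $\overline{B_{2t}}$. Take $\sigma=c't$ in $B_{3t}$ and $\sigma=\min\{1,|U|^{-1/a}\}$ elsewhere. By \eqref{zone}, $\cE_\rho[G]\leq\eta$ if $c'$ is small, and then $\cC_\rho[G]\leq C(c')t^d\leq\eta$ if $t$ is small.

\smallskip\noindent
{\em The oscillating case: construction.} Otherwise $n-1<m<n$, and we take $\theta$ from Lemma~\ref{Lem phase}. With a radial cut-off function we interpolate between $\theta$ and $\bar\theta$. This gives a phase $\hat\theta$ equal to $\theta$ for $|x|\leq\frac12R_1$ and to $\bar\theta$ for $|x|\geq\frac34R_1$. Define $R_*$ by $\bar\theta(R_*\ee)=\ell_0$. By Lemma~\ref{Lem Theta}(i),
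\begin{equation}\label{Rstar}
R_*=s^{-1/\gamma}R_1(1+o(1)),\qquad R_*|\nabla\bar\theta(R_*\ee)|=\gamma s\Lambda_1(1+o(1)).
\end{equation}
We define a function $\widetilde W$ on $\{D\geq D_0\}$ in three pieces.

\emph{Layers.} Let $Y$ be given by Lemma~\ref{Lem layer} for $\hat\theta$. Put
$$\hat Y(x,\cdot)=Y(x,\cdot)-\big(Y_s(x,0)+Y_s(x,\pi)\big)\chi_3,$$
where $\chi_3\in C^\infty[0,\pi]$ vanishes near $0$, $\chi_3(\pi)=0$ and $\chi_3'(\pi)=1$. For $|x|\leq R_*$ outside the tube $\{r<R(z)\}$, set
$$\widetilde W=(-1)^j\,\hat Y(x,\hat\theta-\Lambda-\pi j)\quad\text{where }0\leq\hat\theta-\Lambda-\pi j\leq\pi,\quad j=0,1,\dots$$
Since $\hat Y_s(x,\pi)=-\hat Y_s(x,0)$, this function is $C^1$.

\emph{Tube.} For $r\leq R(z)$ take the function of Lemma~\ref{Lem tube} and add $\phi(z)R\,\chi_3(\pi r/R)$. Here $\phi$ is chosen so that $\widetilde W$ is $C^1$ across $r=R(z)$. By Lemma~\ref{Lem phase}, $\phi\in\cO(\Lambda^{-J}P_kR^{-a-1})$.

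\emph{Exterior.} Near $|x|=R_*$ the function defined so far is radial, and it vanishes on this sphere because $\ell_0\in\Lambda+\pi\N$. By \eqref{Lambda} and \eqref{Rstar}, on this sphere
$$R_*^{a+1}|\nabla\widetilde W|=P_l'\,s^{a+1}(1+o(1)).$$
The left hand side is continuous in $s$, so we can fix $s$ such that it equals $P_l'$. With $\lambda_0=R_*/\varrho_l\geq\ell^{1/(2\gamma)}$ and the appropriate sign, $\widetilde W=\pm\lambda_0^{-a}U(x/\lambda_0)$ is then a $C^1$ continuation to $|x|\geq R_*$.

Finally we multiply $\widetilde W$ by a cut-off function which vanishes for $D\leq D_0$ and equals $1$ for $D\geq2D_0$. The result, again called $\widetilde W$, is $C^1$ and piecewise $C^2$. We put $W=\pm\lambda_0^a\widetilde W(\lambda_0\,\cdot)$, so that $W=U$ for $|x|\geq\varrho_l$. This gives (i) for large $k$.

\smallskip\noindent
{\em The oscillating case: estimates.} We work in the variables of $\widetilde W$. Returning to $W$ leaves sizes unchanged and multiplies costs by $\lambda_0^{-d}$. Split $-\Delta\widetilde W-f(\widetilde W)=G_1+G_2+G_3$, where $G_1$ is the part in $\{D\leq2D_0\}$ and $G_2$ is the part in $\{\frac12R_1\leq|x|\leq R_*\}$.

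In the layers $|\widetilde W|+E^{-1}|\nabla\widetilde W|\leq CE^a$, with $E\leq C\ell\Phi/d_K\leq\ell^C$. In the tube $|\widetilde W|+R|\nabla\widetilde W|\leq C\ell^\eps R^{-a}$ by \eqref{epsprime}, with $R\geq\ell^{-C}$. Lemma~\ref{Lem layer} applies with $\Lambda^{-1/2}$ in place of $\delta$. Together with Lemmas~\ref{Lem tube} and \ref{Lem phase} it gives
$$|\widetilde W|\leq\ell^C\ \text{ in }B_{4R_1},\qquad|G_3|\leq\ell^C(\Lambda^{-J/2}+\delta^I).$$
Given $M\geq1$, we choose $I$ depending on $\eps,M$, and $J$ depending on $\eps',M$, so large that $|G_3|\leq\ell^{-M}$, $\Lambda^{-J/2}\leq\ell^{-c_2}$ and $\Lambda^{J-1}\geq R_1$.

For $D_0\leq D\leq4D_0$ we have $\ell\Theta\leq C\ell^\eps$. By Lemma~\ref{Lem Theta}(iii), $d_K\geq D_0\ell^{-C\eps}$ in the layers there, and likewise $R\geq D_0\ell^{-C\eps}$. Hence
$$|\widetilde W|\leq(\ell^{C\eps}/D_0)^a\ \text{ for }D\leq4D_0,\qquad|G_1|\leq(\ell^{C\eps}/D_0)^{a+2}.$$
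For $\frac14R_1\leq|x|\leq4R_1$ we have $|\widetilde W|\leq C(\Lambda/R_1)^a$; for $|x|\geq R_*$ this follows from the monotonicity of the energy in Lemma~\ref{Lem ODE}. By \eqref{radial},
$$|G_2|\leq C(\Lambda/R_1)^{a+2}\ell^{-c_2}.$$

Now choose $\sigma=D_0\ell^{-C_3\eps}$ for $D\leq4D_0$, $\sigma=R_1\Lambda^{-2}$ for $\frac14R_1\leq|x|\leq4R_1$, and $\sigma=\ell^{-C_3}$ in the rest of $B_{R_1/4}$. Beyond $4R_1$ take the rescaling of $\min\{1,|U|^{-1/a}\}$. If $C_3=C_3(n,p,q)$ is large, then $\sigma\leq|\widetilde W|^{-1/a}$ and the size of $G_1$ is at most $\ell^{-\eps}$. We have $\rho=\sigma$ on the supports of $G_1$ and $G_2$, and $\ell^{-C}\leq\rho\leq R_1$ on that of $G_3$. By \eqref{zone} and $R_1\leq2\lambda_0$, in the variables of $W$,
\begin{gather*}
\cE_\rho[G]\leq\ell^{-\eps}+C\ell^{-c_2}+\ell^{C-M},\\
\cC_\rho[G]\leq C\ell^{\,nC_3\eps-d/(2\gamma)}+C\Lambda^{2n}\ell^{-\kappa c_2}+\ell^{C-\kappa M}.
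\end{gather*}
We fix the parameters in the following order. First take $\eps$ with $nC_3\eps<d/(2\gamma)$. Next take $M$ so large that the last exponents in both lines are negative, and then $I$. Next take $\eps'$ so small that \eqref{epsprime} and \eqref{radial} are available and $2n\eps'<\kappa c_2$. Finally take $J$. Both right hand sides then tend to zero as $k\to\infty$, which proves (iii). \qed

\end{document}
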